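\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\Sch}{\mathrm{Sc}}
\renewcommand{\phi}{\varphi}
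\renewcommand{\hat}{\widehat}

\title{Mode-wise Obukhov--Corrsin and Batchelor laws,\\ uniformly in the Reynolds and Schmidt numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Obukhov, Corrsin and Batchelor predicted the spectrum of a passive scalar stirred by a velocity that is $\alpha$-H\"older down to a length $\eta$ and smooth below it. The Fourier mass at frequency $k$ should be of order $|k|^{-d-1+\alpha}$ up to $|k|=\eta^{-1}$, and of order $\eta^{1-\alpha}|k|^{-d}$ from there to the diffusive cutoff. We prove both laws for each individual Fourier mode, with constants independent of $\eta$ and of the diffusivity. The velocity is an explicit stationary random field in dimension $d\geq3$, with finite correlation times, in which small eddies are swept by larger ones. For $d=3$ and $\alpha=1/3$ it has Kolmogorov's spectrum, and the scalar obeys the $k^{-5/3}$ and $k^{-1}$ laws on every annulus of unit width in the respective ranges.
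\end{abstract}

\section{Introduction}

Consider a scalar on $\T^d=\R^d/\Z^d$ that is injected at large scales, stirred, and diffused:
\begin{equation}\label{eq:forced}
\partial_t\psi_t+u\cdot\nabla\psi_t-\nu\Delta\psi_t=g\,\dot W_t,\qquad \psi_0=0 .
\end{equation}
The velocity $u$ is random, stationary and divergence-free, and $W$ is an independent standard Brownian motion. Our subject is the equilibrium spectrum
\[
E(k):=\lim_{t\to\infty}\E|\hat\psi_t(k)|^2,\qquad k\in\Z^d .
\]

A turbulent velocity has increments of size $|x-y|^\alpha$, with $\alpha$ close to $1/3$, down to the Kolmogorov length $\eta$, and it is smooth below $\eta$. For such a velocity, Obukhov~\cite{Obu}, Corrsin~\cite{Cor} and Batchelor~\cite{Bat} predicted that
\begin{equation}\label{eq:prediction}
E(k)\approx
\begin{cases}
|k|^{-d-(1-\alpha)} & \text{for } 1\ll|k|\leq\eta^{-1},\\
\eta^{1-\alpha}|k|^{-d} & \text{for } \eta^{-1}\leq|k|\ll k_\nu:=(\nu\eta^{1-\alpha})^{-1/2}.
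\end{cases}
\end{equation}

For velocities that are not white in time, the rigorous results we know of concern sums of $E(k)$ over many modes, and they treat one line of~\eqref{eq:prediction} at a time. Bedrossian, Blumenthal and Punshon-Smith~\cite{BBPS} proved the second line summed over balls. Cooperman and Rowan~\cite{CR} refined this to most annuli of constant width. In both works the constants depend on the smoothness of $u$, so $\eta$ cannot be sent to zero. The first line has been approached through the regularity and the increments of the scalar, which control sums over shells whose width is comparable to their radius. The mode-wise statement is not a formal consequence of the summed ones: there are flows with the correct cumulative spectrum whose Fourier mass avoids most directions~\cite{BH,BC}.

Here we prove~\eqref{eq:prediction} as it is written, for a stationary flow built from a hierarchy of random eddies. Theorem~\ref{thm:main} gives matching upper and lower bounds at every frequency of both ranges, including the crossover, with constants independent of $\eta$ and $\nu$. The main new ingredient is Theorem~\ref{thm:particle}. It says that, given the large eddies, the position of a tracer has a law that is smooth to high order, however many generations of smaller eddies act on it.

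\subsection{Setting and assumptions}

Fix $d\geq3$, $\alpha\in(0,1)$, and a real $g\in C^\infty(\T^d)$ with $\int g=0$ and $\|g\|_{L^2}=1$. The velocity depends on an amplitude $\eps>0$, a large integer $M$, and the number $N\geq1$ of generations. Put
\[
\lambda:=M^{1/(1-\alpha)},\qquad \ell_n:=\lambda^{-n},\qquad \tau_n:=M^{-n}=\ell_n^{1-\alpha},\qquad \eta:=\ell_N .
\]
A \emph{lifetime of generation $n$}, for $1\leq n\leq N$, is an interval $[j\tau_n,(j+1)\tau_n)$ with $j\in\Z$.

\paragraph{Profiles.}
Let $\chi\in C_c^\infty(\R^d)$ be radial, positive for $|x|<3$ and zero elsewhere, with $\hat\chi>0$. (Convolve a radial bump with itself and multiply by a Gaussian.) Let $\mathcal V$ be the finite-dimensional space of divergence-free fields $\nabla\cdot(\chi\Omega)$, where $\Omega$ is an antisymmetric matrix of polynomials of degree at most $3$. A \emph{profile} is a random $V\in\mathcal V$ whose density is smooth, compactly supported, positive at $0$, and a function of $\|V\|_{L^2}$. Its law is symmetric and isotropic.

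\paragraph{Centers.}
Each lifetime $I$ of generation $n$ has its own independent \emph{input}. This is a sequence $\mathcal P_1,\mathcal P_2,\dots$ of independent Poisson processes on $\T^d$ of intensity $\ell_n^{-d}$, in which every point $y$ carries an independent profile $V_y$. We accept points in rounds. At round $j$, a location is \emph{uncovered} if it is farther than $2\ell_n$ from all points accepted in earlier rounds. A point $y\in\mathcal P_j$ is accepted if the closed ball of radius $\ell_n$ about $y$ contains an uncovered location and no other point of $\mathcal P_j$. Let $\Xi_I$ be the set of accepted points.

The set $\Xi_I$ is $\ell_n$-separated, and its law is translation invariant. A cube of diameter $\ell_n$ becomes covered in each round with conditional probability at least $c(d)>0$. So almost surely every location is within $2\ell_n$ of $\Xi_I$.

\paragraph{The velocity.}
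Let $u_{<n}:=u_1+\dots+u_{n-1}$, and let $\Phi^n_{t,t'}$ be the flow of $u_{<n}$ from time $t$ to time $t'$. For $t$ in a lifetime $I$ of generation $n$, define
\begin{equation}\label{eq:velocity}
u_n(t,x):=\eps\,\ell_n^\alpha\sum_{y\in\Xi_I}V_y\Big(\frac{x-\Phi^n_{\inf I,t}(y)}{\ell_n}\Big),\qquad u:=u_1+\dots+u_N .
\end{equation}
Each eddy keeps its shape while its center is carried by the larger eddies. In~\eqref{eq:forced} we shift time by an independent uniform variable on $[0,\tau_1]$, which makes $u$ stationary. We check in Section~\ref{ss:prelim} that, uniformly in $N$, the field $u$ is bounded in $L^\infty_tC^\alpha_x$ and
\begin{equation}\label{eq:K41}
\E|\hat u(t,k)|^2\approx|k|^{-d-2\alpha}\qquad\text{for }1\leq|k|\leq\eta^{-1}.
\end{equation}
The viscosity that corresponds to the cutoff $\eta$ is $\eta^{1+\alpha}$. We therefore define the Reynolds number, the Schmidt number, and the turnover time at wavenumber $R$ by
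\[
\Rey:=\eta^{-(1+\alpha)},\qquad \Sch:=\eta^{1+\alpha}/\nu,\qquad \tau(R):=\min(R,\eta^{-1})^{\alpha-1}.
\]
We always assume $\nu>0$ and $\Sch\geq1$, so that $k_\nu=\eta^{-1}\Sch^{1/2}\geq\eta^{-1}$. The constants $C,c>0$, and those implicit in $\approx$, may depend on $d,\alpha,\eps,M,g$ and the law of the profiles. \emph{They never depend on $N$ or $\nu$.}

\subsection{Main results}

The right side of~\eqref{eq:prediction} equals $\tau(|k|)|k|^{-d}$ in both ranges.

\begin{theorem}\label{thm:main}
Let $\eps$ be sufficiently small, and let $M$ be sufficiently large depending on $\eps$. Then for every $g$ as above there is a constant $C$ such that, for all $N\geq1$ and $0<\nu\leq\eta^{1+\alpha}$,
\begin{align}
E(k)&\leq C\,\tau(|k|)\,|k|^{-d} &&\text{for every }k\in\Z^d\text{ with }1\leq|k|\leq k_\nu,\label{eq:upper}\\
E(k)&\geq C^{-1}\tau(|k|)\,|k|^{-d} &&\text{for every }k\in\Z^d\text{ with }C\leq|k|\leq k_\nu/C.\label{eq:lower}
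\end{align}
\end{theorem}

Summing gives the estimate on annuli studied in~\cite{CR}, now in both ranges and without exceptional radii. It also determines the total variance.

\begin{corollary}\label{cor:sums}
In the setting of Theorem~\ref{thm:main}, for all $C\leq r\leq k_\nu/C$ and $1\leq h\leq r$,
\[
\sum_{r\leq|k|\leq r+h}E(k)\approx\frac{h\,\tau(r)}{r}.
\]
Moreover, $\sum_kE(k)\approx1+\eta^{1-\alpha}\log\Sch$.
\end{corollary}

\begin{remark}
Take $d=3$ and $\alpha=1/3$. The mass of a unit annulus is then of order $r^{-5/3}$ up to $r=\Rey^{3/4}$, and of order $\Rey^{-1/2}r^{-1}$ from there to $r\approx\Rey^{3/4}\Sch^{1/2}$. The factor $\Rey^{-1/2}$ is the one in Batchelor's original formula. The total variance is of order $1+\Rey^{-1/2}\log\Sch$, the form that is compared with simulations in~\cite{DSY}.
\end{remark}

The passage from shells to single modes rests on an estimate for one particle. Let $B$ be $\sqrt{2\nu}$ times a standard Brownian motion in $\R^d$, independent of $u$. Let $X_{t,t'}$ be the flow of $\dif X=u(t,X)\,\dif t+\dif B$, for the unshifted field~\eqref{eq:velocity}. Write $e_k(x):=e^{-2\pi ik\cdot x}$, and let $\cH_n$ be the $\sigma$-algebra generated by all inputs of generations less than $n$.

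\begin{theorem}\label{thm:particle}
Fix $p\geq1$. Let $\eps$ be sufficiently small and then $M$ sufficiently large. For $1\leq n\leq N$, $t_0\in\tau_n\Z$, $\tau_n\leq t_1-t_0\leq2\tau_n$ and $0<|k|\leq k_\nu$, almost surely
\[
\sup_x\big|\E[e_k(X_{t_0,t_1}(x))\mid\cH_n]\big|\leq C_p\,(\ell_n|k|)^{-2p},
\]
where $C_p$ is independent of $n$, $N$ and $\nu$.
\end{theorem}

\section{Discussion}

\subsection{Background and previous results}

\subsubsection{Physical background}

The source in~\eqref{eq:forced} injects variance at rate one. If this variance spends a time $\tau(R)$ in the octave around wavenumber $R$, then that octave holds mass $\tau(R)$. For $R\leq\eta^{-1}$ the relevant time is the turnover time of the eddies of size $1/R$. At larger wavenumbers there are no such eddies, and the time is set by the strain of the smallest ones. To reach~\eqref{eq:prediction} one further assumes that the mass of an octave is shared evenly among its modes. Section~\ref{ss:shells} proves the upper bound on the residence time. The even sharing is proved in Sections~\ref{ss:upper} and~\ref{ss:lower}.

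\subsubsection{Remarks on the model}

If small eddies stood still, a tracer would be swept across them long before they had turned over, and the classical time scales would be lost. Armstrong and Vicol~\cite{AV} deal with this by composing each scale with the flow of the larger ones. Transporting only the centers, as in~\eqref{eq:velocity}, is the mechanism of the kinematic model of Fefferman and Mayboroda~\cite{FM} and of Jimenez, Mayboroda, De Lellis, Spergel and Engelstein~\cite{JMDSE}. Our field is a variant of that model, and we claim no novelty for the mechanism.

The rule for the centers is a version of random sequential packing~\cite{Pen}. It gives bounded overlap, complete coverage and exponential decay of dependence. A randomly shifted lattice would have long-range order, which is dangerous for an upper bound on single modes.

\subsubsection{Previous results on the two ranges}

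At fixed Reynolds number, the results of~\cite{BBPS,CR} apply to broad classes of mixing flows, including the stochastic Navier--Stokes equations in two dimensions. For bounded velocities with compact Fourier support, the lower bound of~\cite{CR} has no exceptional radii. Cumulative laws with deterministic sources are proved in~\cite{LM,BC}.

For rough velocities, the best understood case is Kraichnan's white-in-time model~\cite{Kra}, where the two-point function solves a closed equation. Anomalous regularization for this model is proved in~\cite{GGM}. Rowan~\cite{Row} obtains its spectrum on the torus, on geometric annuli and up to logarithms. The same paper gives a conditional result of this form for time-correlated fields, and notes that a lower bound on single modes would likely need much finer control. For regularity of scalars in rough fields that are not white in time, see~\cite{CCS,HCR,BSW,ABK}.

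The works closest to ours are those of Fefferman and Mayboroda~\cite{FM} and De Lellis~\cite{DL}. Between them they establish Richardson dispersion, anomalous dissipation and an Obukhov--Corrsin--Yaglom law for the kinematic model. The appearance of the Obukhov--Corrsin exponent in a flow of swept eddies is thus not new. To our knowledge, Theorem~\ref{thm:main} is the first mode-wise Obukhov--Corrsin law for a velocity with nonzero correlation time, and the first Batchelor law for such a velocity that is uniform in the Reynolds number. The proof uses none of the results just listed.

\subsection{The dissipative range and the total variance}

The energy balance for~\eqref{eq:forced} reads $8\pi^2\nu\sum_k|k|^2E(k)=1$. Hence
\begin{equation}\label{eq:tail}
\sum_{|k|\geq R}E(k)\leq\frac{\eta^{1-\alpha}}{8\pi^2}\Big(\frac{k_\nu}{R}\Big)^2 ,
\end{equation}
and the range in~\eqref{eq:lower} is optimal up to a constant factor.

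\begin{proof}[Proof of Corollary~\ref{cor:sums}]
The annulus contains $\approx hr^{d-1}$ lattice points, as one sees by counting along lines parallel to an axis. This gives the first claim. The upper bound on the total follows from~\eqref{eq:upper} and~\eqref{eq:tail}. When $\Sch$ is large, \eqref{eq:lower} bounds the total below by $c\eta^{1-\alpha}\log\Sch$. Finally, the total is $\int_0^\infty\E\|\phi_t\|_{L^2}^2\,\dif t$, where $\phi_t$ is the unforced solution with datum $g$. Since $|\frac{\dif}{\dif t}\int\phi_tg|\leq C$, it is always at least $c$.
\end{proof}

\subsection{Overview of the argument}

Let $|k|\approx\ell_m^{-1}$. We reveal the randomness in stages. At stage $n$ we know all generations less than $n$, and the whole history up to a time about $\tau_n$ before the present. The Fourier coefficient is the sum of the corresponding martingale increments.

The $n$th increment is a sum of about $\ell_n^{-d}$ nearly independent local contributions. Its variance is therefore at most $\ell_n^d$ times the mass of the scalar at scale $\ell_n$, which is of order $\tau_n$. For $n=m$ this is the desired bound. For $n<m$ it is too large by a factor $(\ell_n|k|)^{d+1-\alpha}$. Theorem~\ref{thm:particle} recovers this factor.

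To prove Theorem~\ref{thm:particle} we integrate by parts in the profile of one eddy of generation $n$. The true trajectory depends on that profile in a wildly unstable way, because the smaller eddies are chaotic. However, the law of a single trajectory is unchanged if each new family of small eddies is translated so as to be born in the frame of the particle. In this coupling, a perturbation affects the small eddies only through the strain that they feel. The trajectory then has bounded derivatives, uniformly in the number of generations. The coupling is related to the quasi-Lagrangian variables of Belinicher and L'vov~\cite{BL}.

The bounds on shells use Nash's argument~\cite{Nash} for $|k|\leq\eta^{-1}$. Beyond $\eta^{-1}$ they use a Lyapunov functional modeled on Kraichnan's diffusion in wavenumber~\cite{Kra}; compare the use of negative Sobolev norms in~\cite{GGM}. We estimate variances by local resampling, as in stochastic homogenization~\cite{GO}. For the lower bound, a flux argument in the spirit of~\cite{CCFS,CR,Row} puts mass in every wide shell. We then show that fresh eddies scatter a fair share of this mass into each mode.

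\subsection{Scope of the results and role of the hypotheses}

The velocity is synthetic, and we make no claim about solutions of the Navier--Stokes equations. Nor do we settle the question of~\cite{CR} whether every annulus is charged for a general stationary mixing flow.

Small $\eps$ makes the flow during one lifetime nearly linear in the profiles. Large $M$ makes the coupling stable, and it lets the last generation dominate the strain. Both parameters stay fixed as $N\to\infty$, so the scales are geometrically spaced and no logarithm is lost. The assumption $d\geq3$ is used only to sum $j^{-d/2}$ in Section~\ref{ss:shells}.

\section{Proof of the main results}

\subsection{Preliminaries}\label{ss:prelim}

Fix
\[
\vartheta:=\alpha/20,\qquad \sigma:=\alpha\vartheta/8,\qquad \text{an integer }p\geq(d+3)/\vartheta,\qquad q:=2p+1 .
\]
The constants in $O(\cdot)$, and the constant $C_0$ below, are also independent of $\eps$ and $M$. We assume $M\geq\eps^{-2}$. Note that $M/\lambda=\lambda^{-\alpha}$ can be made as small as we like. We write $\|\cdot\|$ for the norm of $L^2(\T^d)$.

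From now on $u$ is the unshifted field. The solution operator of the unforced equation is $S_{t,t'}f=\E_B[f\circ X_{t,t'}^{-1}]$, where $\E_B$ averages over $B$. Fix $s$ and put
\[
\phi_t:=S_{s,t}g,\qquad E_s(k):=\int_s^\infty\E|\hat\phi_t(k)|^2\,\dif t,\qquad \cT_n:=\tau_n\Z\cap(s,\infty).
\]
By the It\^o isometry and stationarity, $E(k)$ is the average of $E_s(k)$ over $s\in[0,\tau_1]$. We prove Theorem~\ref{thm:main} for $E_s$, uniformly in $s$. The flow preserves volume, so
\begin{equation}\label{eq:duality}
\hat\phi_t(k)=\int\phi_{t'}(x)\,\E_B\,e_k(X_{t',t}(x))\,\dif x\qquad(s\leq t'\leq t).
\end{equation}

\paragraph{Bounds on the velocity.}
\emph{Units of generation $n$} are those in which $\ell_n=\tau_n=1$. In these units the diffusivity is at most $1$, and for each fixed $j\geq1$,
\begin{equation}\label{eq:ubounds}
\nabla^ju_n=O(\eps),\quad \nabla^ju_{<n}=O(\eps/M),\quad u_{\geq n}=O(\eps),\quad u(t,x)-u(t,y)=O(\eps|x-y|^\alpha).
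\end{equation}
Indeed, if $|\nabla u_{<n}|\leq1$, the centers of generation $n$ remain $1/e$-separated during their lifetime. This bounds $u_n$ and its derivatives, and~\eqref{eq:ubounds} follows by induction on $n$ and summation of geometric series.

Given $\cH_n$ and the centers, the profiles of generation $n$ are independent and centered. So different generations are uncorrelated. In the original units, isotropy gives, for $j\in\Z^d\setminus\{0\}$ and $\zeta\in\R^d$,
\begin{equation}\label{eq:uspec}
\E|\zeta\cdot\hat u_n(t,j)|^2\approx\ell_n^{d+2\alpha}\,\E|\hat V(\ell_nj)|^2\,\frac{|\zeta\wedge j|^2}{|j|^2}.
\end{equation}
The function $\E|\hat V|^2$ is continuous and rapidly decreasing. It is positive away from $0$ because $\hat\chi>0$. Summing over $n$ proves~\eqref{eq:K41}.

\paragraph{Quadratic forms.}
For $0<\ell'\leq\ell\leq1$, put
\[
\osc_\ell(f)^2:=\sum_k\min(|\ell k|^2,1)|\hat f(k)|^2,\qquad
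Q_{\ell,\ell'}(f):=\sum_{k\neq0}\min(|\ell k|^2,1,|\ell'k|^{-\sigma})|\hat f(k)|^2,
\]
and $Q_\ell:=Q_{\ell,\ell}$. We have $\osc_\ell(f)^2\approx\ell^{-d}\iint_{|x-y|\leq\ell}|f(x)-f(y)|^2$ and $\|f(\cdot+r)-f\|\leq C(1+|r|/\ell)\osc_\ell(f)$. Moreover,
\begin{equation}\label{eq:mono}
\begin{aligned}
\osc_{\ell_n}(S_{t,t'}f)&\leq C\osc_{\ell_n}(f)&&\text{if }0\leq t'-t\leq\tau_n,\\
Q_{\ell,\ell'}(S_{t,t'}f)&\leq CQ_{\ell,\ell'}(f)&&\text{if }0\leq t'-t\leq\tau_N.
\end{aligned}
\end{equation}
For the first bound, note that $X_{t,t'}^{-1}$ preserves volume and, by~\eqref{eq:ubounds}, maps pairs at distance at most $\ell_n$ to pairs at distance at most $C\ell_n$. For the second, $|\nabla u|\leq C/\tau_N$ shows that $S_{t,t'}$ has norm at most $e^{C(t'-t)/\tau_N}$ on mean-zero functions in $\dot H^a$, for $|a|\leq1$. Apply this with $a=1,0,-\sigma/2$ to the parts of $f$ in the three frequency ranges that appear in $Q_{\ell,\ell'}$.

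\subsection{Locality}

For a kernel $K$ and a real function $f$, write $K[f]:=\iint K(x,y)f(x)f(y)\,\dif x\,\dif y$. We will apply the next lemma to kernels that satisfy its hypotheses up to a constant factor.

\begin{lemma}\label{lem:kernel}
Let $K$ be a Hermitian kernel on $\T^d\times\T^d$ with $\int K(x,y)\,\dif y=0$. Suppose that $\ell'\leq\ell\leq1$, that $\delta\leq1$, and that
\[
|K(x,y)|\leq\min\big(\delta,(1+|x-y|/\ell)^{-p}\big),\qquad
|K(x',y)-K(x,y)|\leq\Big(\frac{|x-x'|}{\min(|x-y|,\ell')}\Big)^{\alpha/2}.
\]
Then $K[f]=O\big(\delta^{1-2\vartheta}\ell^dQ_{\ell,\ell'}(f)\big)$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $d,\alpha,p$. We may replace $K$ by its real part, which is symmetric. Let $f_0$ be the part of $f$ with $\ell'|k|<1$, and let $f_i$ be the part with $2^{i-1}\leq\ell'|k|<2^i$. Put $a_i:=\osc_\ell(f_i)$, so that $a_i=\|f_i\|$ for $i\geq1$. Since $|K|\leq\delta^{1-\vartheta}(1+|x-y|/\ell)^{-d-3}$,
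\[
|K[f_0]|=\tfrac12\Big|\iint K(x,y)(f_0(x)-f_0(y))^2\Big|\leq C\delta^{1-\vartheta}\ell^da_0^2 .
\]
Now let $i\geq\max(j,1)$. Then
\[
K_{ij}:=\iint K(x,y)f_i(x)f_j(y)=\iint K(x,y)f_i(x)(f_j(y)-f_j(x)),
\]
so $|K_{ij}|\leq C\delta^{1-\vartheta}\ell^da_ia_j$.

Let $\kappa$ be an even Schwartz mollifier at scale $2^{-i}\ell'$ whose Fourier transform vanishes on the spectrum of $f_i$. In the last display we may replace $K$ by $K-\kappa*_xK$. This kernel is bounded by $C(1+|x-y|/\ell)^{-p}$ and by $C(2^{-i}\ell'/\min(|x-y|,\ell'))^{\alpha/2}$. Using the geometric mean of these bounds gives $|K_{ij}|\leq C2^{-\alpha i/4}\ell^da_ia_j$.

Interpolating the two estimates, $|K_{ij}|\leq C\delta^{1-2\vartheta}2^{-\sigma(i+j)}\ell^da_ia_j$. The lemma follows because $(\sum_i2^{-\sigma i}a_i)^2\leq C\sum_i2^{-\sigma i}a_i^2\leq CQ_{\ell,\ell'}(f)$.
\end{proof}

Let $S^n_{t,t'}:=\E[S_{t,t'}\mid\cH_n]$, so that $S^{N+1}=S$. These operators are doubly stochastic, and by convexity they inherit the bounds on $S$ stated above.

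\begin{lemma}\label{lem:local}
Let $0\leq t_1-t_0\leq2\tau_n$, and condition on $\cH_n$.
\begin{enumerate}
\item[(a)] Let $\cN$ be a Hilbert seminorm with $\cN(h)^2\leq\|h\|^2+\ell_n^{-d}\|h\|_{L^1}^2$ for all mean-zero $h$. Then for every $f\in L^2$ and $n<n'\leq N+1$,
\[
\E\,\cN\big((S^{n'}_{t_0,t_1}-S^n_{t_0,t_1})f\big)^2\leq C\osc_{\ell_n}(f)^2 .
\]
\item[(b)] Let $\cG$ be generated by $\cH_n$ and the inputs of any fixed set of lifetimes. Then the function $h(x):=\E[e_k(X_{t_0,t_1}(x))\mid\cG]$ satisfies $|\operatorname{Cov}(h(x),h(y))|\leq Ce^{-c|x-y|/\ell_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\Phi^n_{t,t_0}(x)$ the \emph{label} of $(t,x)$. For $|t-t_0|\leq3\tau_n$ it is a uniformly bi-Lipschitz function of $x$. Tile $\T^d$ by cubes of side $\approx\ell_n$, with centers $x_i$. Consider the Poisson points of generations $j\geq n$ whose lifetimes meet $[t_0,t_1]$, and sort them into blocks according to the cube that contains their label at birth. The blocks are independent. A superscript $i$ will mean that block $i$ has been resampled.

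Whether a point of generation $j$ and round $r$ is accepted depends only on the input within distance $3r\ell_j$ of it. So for $L\geq C$, a change in the accepted points at label distance $L\ell_n$ from $x_i$ requires that, in one of the two configurations, a nearby location is still uncovered after $cL\ell_n/\ell_j$ rounds. By a union bound, the probability of any change at label distance at least $L\ell_n$ is at most
\[
C\sum_{j\geq n}\frac{\tau_n}{\tau_j}\Big(\frac{L\ell_n}{\ell_j}\Big)^de^{-cL\ell_n/\ell_j}\leq Ce^{-cL}.
\]
The label of a center of generation $j$ moves by at most $C\ell_n^\alpha\tau_j$ during its life. Thus adding generation $j$ enlarges the region where the two velocities may differ by at most $C(\ell_n^\alpha\tau_j+\ell_j)$. The sum of these amounts is at most $C\ell_n$. The label of a particle moves by at most $C(\ell_n+\sup_{[t_0,t_1]}|B_t-B_{t_0}|)$. Consequently there are random integers $L_i\geq1$, with $\PP(L_i\geq L)\leq Ce^{-cL}$, such that $X:=X_{t_0,t_1}$ and $X^i$ agree outside the ball $\mathcal B_i$ of radius $L_i\ell_n$ about $x_i$.

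We use the Efron--Stein inequalities
\[
\E\,\cN(F-\E F)^2\leq\sum_i\E\,\cN(F-F^i)^2,\qquad
|\operatorname{Cov}(F,G)|\leq\sum_i\big(\E|F-F^i|^2\,\E|G-G^i|^2\big)^{1/2},
\]
both of which follow by revealing the blocks one at a time. By Jensen's inequality, $\E|h(x)-h^i(x)|^2\leq Ce^{-c|x-x_i|/\ell_n}$. This gives (b).

For (a), Jensen's inequality reduces us to $n'=N+1$. The function $f\circ X^{-1}-f\circ(X^i)^{-1}$ has mean zero and is supported in $X(\mathcal B_i)=X^i(\mathcal B_i)$. Its squared seminorm is therefore at most $CL_i^d\inf_{a\in\R}\|f-a\|^2_{L^2(\mathcal B_i)}$. If each $L_i$ is replaced by a fixed $L$, these quantities sum to at most $CL^{2d+2}\osc_{\ell_n}(f)^2$. Summing over $L$ with weight $e^{-cL}$ proves (a).
\end{proof}

\subsection{Smoothness of the law of a tracer}\label{ss:particle}

We first construct the coupling described in the overview. All objects are lifted periodically to $\R^d$.

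Fix a lifetime $I$ of generation $n$ and an interval $[t_0,t_1]\subset\overline I$, and use the units of generation $n$. Let $b$ be a background field on $I\times\R^d$ with $b(t,0)=0$. Let $w$ be the sum of $b$ and the eddies of $I$, with their centers carried by $b$. We define a point $Y_I[b]$ by downward recursion on $n$.

If $n=N$, it is the value at $t_1$ of the solution of $\dif Y=w(t,Y)\,\dif t+\dif B$ that starts from $0$ at $t_0$. If $n<N$, we start from $0$ at $t_0$ and pass in turn through the lifetimes $J$ of generation $n+1$ that meet $(t_0,t_1)$. Suppose that we enter $\overline J\cap[t_0,t_1]=[t',t'']$ at the point $x$. Let $\gamma$ be the integral curve of $w$ on $\overline J$ with $\gamma(t')=x$. The field seen from $\gamma$ is, after rescaling space and time to the units of $J$,
\begin{equation}\label{eq:bJ}
b_J(\cdot,y):=\frac\lambda M\big(w(\cdot,\gamma+y/\lambda)-w(\cdot,\gamma)\big).
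\end{equation}
We leave $J$ at the point
\begin{equation}\label{eq:step}
\gamma(t'')+\lambda^{-1}Y_J[b_J],
\end{equation}
where $Y_J$ refers to the interval $[t',t'']$. The last exit point is $Y_I[b]$.

Define $\tilde X_{t_0,t_1}(x)$ by the same rule with $w=u_{\leq n}$ and starting point $x$, now on any interval of length at most $2$. For $n=N$ this is just $X_{t_0,t_1}(x)$. In general,
\begin{equation}\label{eq:samelaw}
\text{for each fixed $x$, given $B$ and $\cH_{n+1}$, the points $\tilde X_{t_0,t_1}(x)$ and $X_{t_0,t_1}(x)$ have the same law.}
\end{equation}
Indeed, $\gamma$ is independent of the inputs of $J$ and of the lifetimes inside $J$. Passing to the frame of $\gamma$ translates each of these inputs by a vector, which does not change their joint law. In that frame, the centers and the particle obey the original equations with background $b_J$. So~\eqref{eq:samelaw} follows by downward induction on the generation.

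Call a smooth one-parameter family $b(z;t,x)$ \emph{admissible} if $b(z;t,0)=0$ and, at $z=0$,
\begin{equation}\label{eq:admissible}
|\partial_z^i\nabla^jb|\leq(1+|x|)^i\qquad\text{for }i\leq q,\quad1\leq i+j\leq q+1 .
\end{equation}
For a lifetime $I$ of generation $N$, let $\beta_I:=\eta^{-1}\sup_{t,t'\in I}|B_t-B_{t'}|$. Define
\[
Z_I:=C_0(1+\beta_I)^q\quad\text{in generation }N,\qquad
Z_I:=C_0\prod_{J}(1+C_0\lambda^{-1}Z_J)\quad\text{in generation }n<N,
\]
where $J$ runs over the $M$ lifetimes of generation $n+1$ in $I$. The variable $Z_I$ depends only on the increments of $B$ on $I$.

\begin{lemma}\label{lem:coupling}
If $C_0$ and then $M$ are large enough, every admissible family satisfies
\[
1+|Y_I[b]|\leq Z_I^{1/q},\qquad|\partial_z^iY_I[b]|\leq Z_I^{i/q}\quad(1\leq i\leq q)
\]
at $z=0$, for all values of the inputs.
\end{lemma}

\begin{proof}
All derivatives are taken at $z=0$. Say that a point $x(z)$ has \emph{size} $\Lambda$ if $1+|x|\leq\Lambda$ and $|\partial_z^ix|\leq\Lambda^i$ for $1\leq i\leq q$. By Gr\"onwall's inequality and the chain rule, a center that comes within distance $3$ of a fixed location $x$ has size $O(1+|x|)$. The eddies have bounded overlap, so $w$ satisfies~\eqref{eq:admissible} up to a factor $O(1)$, and $w=O(1+|x|)$. If $n=N$, the same argument shows that $Y_I[b]$ has size $O(1+\beta_I)$, as required.

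Let $n<N$, and assume the lemma for generation $n+1$. Suppose that we enter $J$ at a point of size $\Lambda$. Since $J$ has length $1/M$, the curve $\gamma$ has size $(1+O(1/M))\Lambda$ throughout $J$. From~\eqref{eq:bJ}, for indices as in~\eqref{eq:admissible},
\begin{align*}
\partial_z^i\nabla^jb_J&=O\big(M^{-1}(\Lambda+|y|/\lambda)^i\big)&&(j\geq1),\\
\partial_z^ib_J&=O\big(M^{-1}\min(|y|,\lambda)(\Lambda+|y|/\lambda)^i\big)&&(i\geq1).
\end{align*}
Considering $|y|\leq\lambda$ and $|y|>\lambda$ separately, we see that both bounds are $O(M^{-1}\Lambda^i(1+|y|)^i)$. Hence $z\mapsto b_J(z/\Lambda)$ is admissible when $M$ is large.

By the induction hypothesis, $Y_J[b_J]$ has size $\Lambda Z_J^{1/q}$. The exit point~\eqref{eq:step} therefore has a size $\Lambda'$ with
\[
\Big(\frac{\Lambda'}{\Lambda}\Big)^q\leq\max_{1\leq i\leq q}\big(1+O(1/M)+\lambda^{-1}Z_J^{i/q}\big)^{q/i}\leq\big(1+O(1/M)\big)\big(1+O(\lambda^{-1}Z_J)\big).
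\]
The implicit constants do not depend on $C_0$. We start with $\Lambda=1$ and multiply over at most $M$ steps, which proves the lemma.
\end{proof}

Call a lifetime $I$ \emph{good} if $\beta_I\leq\eps^2$ in generation $N$, and if $\lambda^{-1}\sum_JZ_J\leq\eps^2$ in generation $n<N$. This event depends only on $B$.

\begin{lemma}\label{lem:good}
A lifetime of generation $n$ is good with probability at least $c$, and fails to be good with probability at most $C(\ell_nk_\nu)^{-2p}$. Suppose that $t_1-t_0\leq2\tau_n$ and that all lifetimes of generation $n$ that meet $(t_0,t_1)$ are good. Then, in the units of generation $n$,
\begin{equation}\label{eq:close}
\tilde X_{t_0,t_1}=\Phi^{n+1}_{t_0,t_1}+O(\eps^2)\quad\text{in }C^q,
\end{equation}
jointly in the starting point and in the profiles of any two eddies of generation $n$.
\end{lemma}

\begin{proof}
For $n=N$, the variable $\beta_I$ is $\sqrt2(\eta k_\nu)^{-1}$ times the diameter of a standard Brownian path on $[0,1]$. This gives the probabilities, and~\eqref{eq:close} follows from Gr\"onwall's inequality.

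Let $n<N$. Put $\bar Z:=2^qC_0$, and let $z_j$ be the $L^{4p/\alpha}$ norm of $(Z_I-\bar Z)_+$ for $I$ of generation $j$. Then $z_N=O((\eta k_\nu)^{-1})$. For large $M$ we have $C_0(1+C_0\bar Z/\lambda)^M\leq\bar Z$, and so
\[
Z_I\leq\bar Z\prod_J\big(1+C_0\lambda^{-1}(Z_J-\bar Z)_+\big).
\]
The factors are independent. Expanding the product gives, inductively,
\[
z_j\leq\bar Z\big((1+C_0\lambda^{-1}z_{j+1})^M-1\big)\leq2\bar ZC_0\lambda^{-\alpha}z_{j+1}\leq\lambda^{-\alpha/2}z_{j+1}.
\]
Thus $z_j=O((\ell_jk_\nu)^{-\alpha/2})$. If $I$ is not good, the average of $(Z_J-\bar Z)_+$ over $J$ exceeds $\eps^2\lambda^\alpha/2$. This has probability at most $(2\eps^{-2}\lambda^{-\alpha}z_{n+1})^{4p/\alpha}$, which proves both probability bounds.

Now move the entry point into $J$ and the two profiles along any line of unit speed. By~\eqref{eq:ubounds}, the resulting family~\eqref{eq:bJ} is admissible. By Lemma~\ref{lem:coupling} and polarization, the step~\eqref{eq:step} differs from the flow of $u_{\leq n}$ by $O(\lambda^{-1}Z_J)$ in $C^q$. That flow and its inverse have bounded derivatives of orders $1$ to $q+1$. After conjugation by it, $\tilde X$ is a composition of maps whose $C^q$ distances from the identity sum to $O(\eps^2)$. This proves~\eqref{eq:close}.
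\end{proof}

We next record how the flow depends on fresh profiles. Use the units of generation $n$, and let $t_0\in\Z$ and $1\leq t_1-t_0\leq2$. Given $x\neq y$, put $\rho:=\min(|x-y|,1)$. Among the eddies of generation $n$ born at $t_0$, choose a nearest one to $x$ and a nearest one to $y$; they may coincide. Let $\xi$ denote their profiles, and let $v_\xi$ be the sum of these profiles placed at their birth positions. Differentiating the flow in $\xi$ and using~\eqref{eq:ubounds}, we find
\begin{equation}\label{eq:linear}
\Phi^{n+1}_{t_0,t_1}=\Phi^\circ+\eps v_\xi+O(\eps^2)\quad\text{in }C^{q+1},
\end{equation}
jointly in space and $\xi$, where $\Phi^\circ$ is the flow for $\xi=0$. The linear maps
\begin{equation}\label{eq:onto}
\xi\mapsto\big(v_\xi(x),\nabla v_\xi(x)\big)\in\R^d\times\mathfrak{sl}_d,\qquad
\xi\mapsto\Big(v_\xi(x),\frac{v_\xi(y)-v_\xi(x)}{\rho}\Big)\in\R^{2d}
\end{equation}
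have right inverses of norm $O(1)$. For the first map, note that $x$ is within distance $2$ of its center, so the $2$-jet of the potential $\chi\Omega$ at $x$ can be prescribed freely. For small $\rho$, the claim for the second map follows by Taylor's formula. For $\rho$ bounded below, we can prescribe the velocity at $x$ while keeping it zero at $y$: if $y$ lies in the support of the eddy, take $\Omega$ to be $|\cdot-y|^2$ times an affine matrix. The same holds with $x$ and $y$ exchanged.

Suppose that $T(\xi)=T_0+\eps L\xi+O(\eps^2)$ in $C^q$, where $L=O(1)$ is linear and has a right inverse of norm $O(1)$. For small $\eps$, we have the following elementary facts.
\begin{enumerate}
\item[(F1)] $|\E e^{i\zeta\cdot T(\xi)}|\leq C|\zeta|^{-2p}$.
\item[(F2)] The law of $T(\xi)$ dominates $c$ times Lebesgue measure on the ball of radius $c$ about $T_0$.
\item[(F3)] If $T$ also depends on a parameter, with bounded first and second derivatives, then its law is Lipschitz in that parameter for the total variation distance.
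\end{enumerate}
Indeed, $T$ is a uniform submersion, and $\xi$ has a smooth compactly supported density. So (F1) and (F3) follow by integration by parts. The density is positive at $0$, so (F2) follows from the inverse function theorem.

\begin{proof}[Proof of Theorem~\ref{thm:particle}]
We may increase $p$, so we use the value fixed above. By~\eqref{eq:samelaw} we can replace $X$ by $\tilde X$. The event that one of the two lifetimes is not good contributes at most $C(\ell_nk_\nu)^{-2p}\leq C(\ell_n|k|)^{-2p}$. On its complement, condition on everything except $\xi$. By~\eqref{eq:close}, \eqref{eq:linear} and~\eqref{eq:onto}, fact (F1) applies to $\xi\mapsto\tilde X_{t_0,t_1}(x)$.
\end{proof}

\begin{corollary}\label{cor:nash}
For $n\leq N$, $t\in\tau_n\Z$, $j\geq0$ and mean-zero $f$,
\begin{align}
\|S^n_{t,t+\tau_n}f\|^2&\leq\|f\|^2-c\osc_{\ell_n}(f)^2,\label{eq:dirichlet}\\
\|S^n_{t,t+j\tau_n}f\|^2&\leq C(1+j)^{-d/2}\big(\|f\|^2+\ell_n^{-d}\|f\|_{L^1}^2\big).\label{eq:nash}
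\end{align}
\end{corollary}

\begin{proof}
With probability at least $c$, the lifetime is good and the boundedly many other profiles of generation $n$ near $x$ have norm at most $\eps$. On this event, (F2) applies with $T_0=\Phi^n_{t,t+\tau_n}(x)$. So, given $\cH_n$, the law of $X_{t,t+\tau_n}(x)$ dominates $c\ell_n^{-d}$ times Lebesgue measure on the ball of radius $c\ell_n$ about that point. Since $\Phi^n_{t,t+\tau_n}$ is uniformly Lipschitz, the symmetric Markov operator $(S^n_{t,t+\tau_n})^*S^n_{t,t+\tau_n}$ dominates the kernel $c\ell_n^{-d}\mathbf 1_{|x-y|\leq c\ell_n}$. Comparing Dirichlet forms gives~\eqref{eq:dirichlet}.

Normalize $f$ so that the last bracket in~\eqref{eq:nash} equals $1$, and let $f_j:=S^n_{t,t+j\tau_n}f$. By independence, $S^n$ factors over lifetimes of generation $n$. The $L^1$ norm does not increase, and $\hat f_j(0)=0$. Splitting at frequency $r/\ell_n$ therefore gives
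\[
\|f_j\|^2\leq Cr^d+r^{-2}\osc_{\ell_n}(f_j)^2\qquad(0<r\leq1).
\]
Choose $r=c\|f_j\|^{2/d}$. Then~\eqref{eq:dirichlet} yields $\|f_{j+1}\|^2\leq\|f_j\|^2-c\|f_j\|^{2+4/d}$, which implies~\eqref{eq:nash}.
\end{proof}

We need a statement about pairs only for the last generation.

\begin{lemma}\label{lem:pair}
Let $t_0\in\tau_N\Z$ and $\tau_N\leq t_1-t_0\leq2\tau_N$. Let $X,Y$ be the positions at $t_1$ of two particles that start from $x\neq y$ at $t_0$, in the same velocity and with independent noises. Put $\rho:=\min(|x-y|,\eta)$, and condition on $\cH_N$.
\begin{enumerate}
\item[(a)] For $0<|k|\leq k_\nu$, we have $|\E e_k(X-Y)|\leq C(\rho|k|)^{-2p}$.
\item[(b)] Replacing $x$ by $x'$ changes the law of $(X,Y)$ by at most $C(|x-x'|/\rho)^{1/2}$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside an event of probability $C(\rho k_\nu)^{-2p}$, both noises have diameter at most $\eps^2\rho$ on $[t_0,t_1]$. In the units of generation $N$, both stochastic flows are then within $O(\eps^2\rho)$ of $\Phi^{N+1}$ in $C^q$, jointly in space and $\xi$. By~\eqref{eq:linear} and~\eqref{eq:onto}, facts (F1) and (F3) apply to $T=(X,(Y-X)/\rho)$, with parameter $(x'-x)/\rho$ near $0$. This proves (a).

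It also bounds the distance in (b) by $C(|x-x'|+k_\nu^{-1})/\rho$. For a fixed velocity, the standard gradient estimate for a diffusion with $C/\tau_N$-Lipschitz drift bounds the same distance by $C|x-x'|(\nu\tau_N)^{-1/2}=Ck_\nu|x-x'|$. The minimum of these two bounds and $1$ is at most $C(|x-x'|/\rho)^{1/2}$.
\end{proof}

\subsection{Upper bounds on shells}\label{ss:shells}

\begin{proposition}\label{prop:batchelor}
For every $\ell\leq\eta$, we have $\sum_{t\in\cT_N}\E Q_\ell(\phi_t)\leq C$.
\end{proposition}

\begin{proof}
Until the last line, all constants in this proof are independent of $\eps$ and $M$. Work in the units of generation $N$ on one lifetime $[0,1]$, with $B_0=0$ and $\beta:=\beta_{[0,1]}$, and condition on $\cH_N$. Write $u_N(0,\cdot)=\eps v$ and $v_t:=v(\cdot+B_t)$. The law of $v$ is centered and translation invariant.

The larger eddies have gradient $O(\eps^3)$. They therefore change the position of the particle, relative to any center that it meets, by $O(\eps^3(1+\beta))$. Iterating the equation for $A:=\nabla X_{0,1}(x)$ gives
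\[
A=\mathrm{Id}+\eps\Gamma+\eps^2\int_0^1\!\!\int_0^t\nabla(v_{t'}\cdot\nabla v_t)(x)\,\dif t'\dif t+O(\eps^3(1+\beta)),\qquad\Gamma:=\int_0^1\nabla v_t(x)\,\dif t .
\]
Given $B$, the matrix $\Gamma$ has mean zero. So does the double integral, whose mean is the gradient of a constant. Incompressibility and translation invariance also give $\operatorname{tr}\Gamma=0$ and $\E[\Gamma^2\mid B]=0$. Hence the matrix field $r\mapsto\E[\Gamma r\otimes\Gamma r\mid B]$ is divergence-free.

The covariance of $v$ is the periodization of an isotropic tensor supported in the ball of radius $6$. The periodic images play no role on the rotation-invariant event $\{\beta<\lambda/2\}$, which has probability $1-O(\eps)$. For radial $G$, and with $\cD:=r\cdot\nabla$, it follows that
\[
\tfrac12\E[\Gamma r\otimes\Gamma r;\beta<\lambda/2]:\nabla^2G=D\,\cD(\cD+d)G,\qquad D:=\tfrac12\E[\Gamma_{11}^2;\beta<\lambda/2].
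\]
Restricting to small $\beta$ shows that $D\geq c$.

Let $G_\ell$ be the kernel of the multiplier $e^{-\ell^2|k|^2}$, with $\ell\leq\eps^2$, and set
\[
K(x,y):=\ell^d\Big(\E\,G_\ell\big(X_{0,1}(x)-X_{0,1}(y)\big)-\big(G_\ell+\eps^2D\,\cD(\cD+d)G_\ell\big)(x-y)\Big).
\]
Here both particles feel the same noise, and the kernels are periodized. We have
\[
X_{0,1}(x)-X_{0,1}(y)=A(x-y)+O(\eps|x-y|^2),
\]
so Taylor's formula gives $K=O(\eps^3)$. The flow is uniformly bi-Lipschitz and preserves volume. Thus $K$ has Gaussian decay at scale $\ell$, is $O(1/\ell)$-Lipschitz, and has zero marginals. In the original units, Lemma~\ref{lem:kernel} gives $\ell^{-d}K[f]=O(\eps^{5/2}Q_\ell(f))$ for all $\ell\leq\eps^2\eta$.

For $R\geq(\eps^2\eta)^{-1}$, define
\[
F_R(f):=\sum_k\mu(|k|/R)|\hat f(k)|^2,\qquad\mu(r):=\int_0^1e^{-a^2r^2}\,\dif a .
\]
The operator $\cD(\cD+d)$ commutes with the Fourier transform. Since $(\cD+1)\mu=e^{-r^2}$,
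\[
\cD(\cD+d)\mu=\cD e^{-r^2}+(d-1)\cD\mu\leq-c\min(r^2,r^{-1}).
\]
Let $\Sigma_R$ be the quadratic form with multiplier $\min(|k|^2/R^2,R/|k|)$. By Jensen's inequality, $F_R(Sf)\leq\E_BF_R(f\circ X^{-1})$. For $t\in\cT_N$, the function $\phi_t$ is independent of the next input of generation $N$. Therefore
\[
\E F_R(\phi_{t+\tau_N})\leq\E F_R(\phi_t)-c\eps^2\,\E\Sigma_R(\phi_t)+C\eps^{5/2}\int_0^1\E Q_{a/R}(\phi_t)\,\dif a .
\]
Let $\mathcal A:=\sup_{\ell\leq\eps^2\eta}\sum_{\cT_N}\E Q_\ell(\phi_t)$, which is finite because $\nu>0$. Sum the last display over $t$, and use $Q_\ell\leq C\sum_{i\geq0}2^{-\sigma i}\Sigma_{2^i/\ell}$. We obtain $c\eps^2\mathcal A\leq1+C\eps^{5/2}\mathcal A$, so $\mathcal A\leq C\eps^{-2}$ for small $\eps$. Finally, $Q_\ell\approx Q_{\eps^2\eta}$ for $\eps^2\eta\leq\ell\leq\eta$.
\end{proof}

\begin{proposition}\label{prop:shells}
For $1\leq n\leq N$ and $R\geq1$,
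\[
\sum_{t\in\cT_n}\E Q_{\ell_n,\eta}(\phi_t)\leq C\qquad\text{and}\qquad\int_s^\infty\E Q_{1/R}(\phi_t)\,\dif t\leq C\tau(R).
\]
\end{proposition}

\begin{proof}
Let $\phi^n_t:=\E[\phi_t\mid\cH_n]$ and $\Delta^n:=\phi^{n+1}-\phi^n$. Enumerate $\cT_n$ as $t_0<t_1<\cdots$, and put $t_{-1}:=s$. By independence, $\phi^n_t=S^n_{t_j,t}\phi^n_{t_j}$ for $t\geq t_j$. Summing~\eqref{eq:dirichlet} gives
\begin{equation}\label{eq:coherent}
\sum_{j\geq-1}\osc_{\ell_n}(\phi^n_{t_j})^2\leq C .
\end{equation}

\emph{Step 1: generations $n<N$.} By induction on $J$,
\[
\Delta^n_{t_J}=\sum_{j=0}^JS^{n+1}_{t_j,t_J}h_j,\qquad h_j:=(S^{n+1}_{t_{j-1},t_j}-S^n_{t_{j-1},t_j})\phi^n_{t_{j-1}}.
\]
Given $\cH_n$, the function $h_j$ is centered and depends only on the input of the lifetime of generation $n$ that ends at $t_j$. That input enters neither $S^{n+1}_{t_j,t_J}$ nor the terms of larger index. So the terms are orthogonal. Using~\eqref{eq:nash} for generation $n+1$ and then Lemma~\ref{lem:local}(a), we get
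\[
\E\|S^{n+1}_{t_j,t_J}h_j\|^2\leq C(1+J-j)^{-d/2}\,\E\osc_{\ell_n}(\phi^n_{t_{j-1}})^2 .
\]
Since $d\geq3$, this and~\eqref{eq:coherent} give $\sum_J\E\|\Delta^n_{t_J}\|^2\leq C$. For $t\in[t_j,t_{j+1}]$ we have
\[
\Delta^n_t=S^{n+1}_{t_j,t}\Delta^n_{t_j}+(S^{n+1}_{t_j,t}-S^n_{t_j,t})\phi^n_{t_j}.
\]
Another use of Lemma~\ref{lem:local}(a) therefore shows that $\tau_N\sum_{t\in\cT_N}\E\|\Delta^n_t\|^2\leq C\tau_n$.

Now let $n\leq N$ and write $\phi^N=\phi^n+\Delta^n+\dots+\Delta^{N-1}$. The terms are martingale differences. Estimating the first by~\eqref{eq:mono} and~\eqref{eq:coherent}, we find
\begin{equation}\label{eq:mean}
\tau_N\sum_{t\in\cT_N}\E\osc_{\ell_n}(\phi^N_t)^2\leq C\tau_n,\qquad\text{and hence}\qquad\sum_{t\in\cT_n}\E\osc_{\ell_n}(\phi^N_t)^2\leq C.
\end{equation}
For the second bound, use~\eqref{eq:mono} to compare each term after the first with the average over the points of $\cT_N$ in the preceding lifetime.

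\emph{Step 2: the last generation.} Let $\|f\|_*^2:=\sum_k\min(1,|\eta k|^{-\sigma})|\hat f(k)|^2$. We claim that
\begin{equation}\label{eq:last}
\sum_{t\in\cT_N}\E\|\Delta^N_t\|_*^2\leq C .
\end{equation}
This time we expand in the other order:
\[
\Delta^N_{t_J}=\sum_{j=0}^JS^N_{t_j,t_J}(S_{t_{j-1},t_j}-S^N_{t_{j-1},t_j})\phi_{t_{j-1}} .
\]
Given $\cH_N$, the terms are martingale differences in $j$. Fix $j$ and a mean-zero function $f$, and let
\[
f^{(r)}:=S^N_{t_j,t_{j+r}}(S_{t_{j-1},t_j}-S^N_{t_{j-1},t_j})f .
\]
As in Step 1, $\E\|f^{(r)}\|^2\leq C(1+r)^{-d/2}\osc_\eta(f)^2$, conditionally on $\cH_N$.

Suppose now that $\|f\|=1$ and that $f$ has frequencies $|k|\approx2^i/\eta$, with $i\geq1$. Then $\|f^{(r)}\|\leq2$ and $\|f^{(r)}\|_{\dot H^{-1}}\leq Ce^{Cr}2^{-i}\eta$. For $r\leq ci$, the part of $f^{(r)}$ below frequency $2^{i/2}/\eta$ thus has norm at most $C2^{-i/4}$. For these $r$ it follows that $\|f^{(r)}\|_*^2\leq C2^{-\sigma i/2}$, and~\eqref{eq:dirichlet} gives
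\[
\|f^{(r+1)}\|^2\leq(1-c)\|f^{(r)}\|^2+C2^{-i/2}.
\]
The $L^2$ norm is therefore exponentially small in $i$ at $r=\lfloor ci\rfloor$, and it does not increase afterwards. So $\|f^{(r)}\|_*^2\leq C2^{-ci}$ for all $r$, and
\[
\sum_r\E\|f^{(r)}\|_*^2\leq C\sum_r\min\big(2^{-ci},(1+r)^{-3/2}\big)\leq C2^{-ci/3}.
\]
For general $f$, a dyadic decomposition and the Cauchy--Schwarz inequality now give
\[
\sum_r\E\|f^{(r)}\|_*^2\leq C\sum_{i\geq0}2^{-ci}Q_{2^{-i}\eta}(f).
\]
Apply this with $f=\phi_{t_{j-1}}$ and sum over $j$. Proposition~\ref{prop:batchelor} yields~\eqref{eq:last}.

\emph{Step 3: conclusion.} We have $Q_{\ell_n,\eta}(\phi_t)\leq2\osc_{\ell_n}(\phi^N_t)^2+2\|\Delta^N_t\|_*^2$ and $\cT_n\subset\cT_N$. So the first assertion follows from~\eqref{eq:mean} and~\eqref{eq:last}. Together with~\eqref{eq:mono}, the same bounds give $\int_s^\infty\E Q_{\ell_n,\eta}(\phi_t)\,\dif t\leq C\tau_n$. Choosing $\ell_n\approx1/R$ proves the second assertion for $R\leq1/\eta$. For $R\geq1/\eta$ it follows from Proposition~\ref{prop:batchelor} and~\eqref{eq:mono}.
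\end{proof}

\subsection{The upper bound on each mode}\label{ss:upper}

For a frequency $k\neq0$, let $m$ be the least $n\in\{1,\dots,N\}$ with $\ell_n|k|\leq1$, and let $m=N$ if there is none.

\begin{proof}[Proof of~\eqref{eq:upper}]
Let $1\leq|k|\leq k_\nu$ and $t>s$. The times $t_n:=\tau_n(\lfloor t/\tau_n\rfloor-1)$ increase strictly with $n$, and $\tau_n\leq t-t_n<2\tau_n$. Call $n$ \emph{late} if $t_n>s$, and \emph{early} otherwise. For early $n\leq m$, let $\cG_n:=\cH_n$. For late $n\leq m$, let $\cG_n$ be generated by $\cH_n$ and the inputs of all lifetimes that begin before $t_n$. Let $\cG_{m+1}:=\cH_{N+1}$. These $\sigma$-algebras increase, so
\begin{equation}\label{eq:martingale}
\E|\hat\phi_t(k)|^2=\E\big|\E[\hat\phi_t(k)\mid\cG_1]\big|^2+\sum_{n=1}^m\mathsf v_n(t),
\end{equation}
where $\mathsf v_n(t):=\E\big|\E[\hat\phi_t(k)\mid\cG_{n+1}]-\E[\hat\phi_t(k)\mid\cG_n]\big|^2$.

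\emph{Late indices.} By~\eqref{eq:duality}, $\mathsf v_n(t)=\E K[\phi_{t_n}]$, where $K$ is the covariance kernel, given $\cG_n$, of
\[
h(x):=\E[e_k(X_{t_n,t}(x))\mid\cG_{n+1}].
\]
This function does not depend on the inputs of generations $j\geq n$ born before $t_n$. So $K$ is also its covariance given $\cH_n$, and by Lemma~\ref{lem:local}(b) it decays exponentially at scale $\ell_n$. Since $\int h=0$, the marginals of $K$ vanish.

We can write $h(x)=\E_Bh_1(X_{t_n,t_n+\tau_N}(x))$, where $|h_1|\leq1$ and $h_1$ does not depend on the input of generation $N$ born at $t_n$. Average over that input and use Lemma~\ref{lem:pair}(b). This shows that $K$ satisfies the H\"older condition of Lemma~\ref{lem:kernel} with $\ell'=\eta$.

If $n<m$, then $h$ is an average of values of $\E[e_k(X_{t_{n+1},t}(\cdot))\mid\cH_{n+1}]$. By Theorem~\ref{thm:particle}, $|K|\leq C(\ell_n|k|)^{-4p}$. If $n=m$ and $|k|\leq1/\eta$, we simply use $|K|\leq1$. In both cases Lemma~\ref{lem:kernel} gives
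\[
\mathsf v_n(t)\leq C\ell_n^d(1+\ell_n|k|)^{-p}\,\E Q_{\ell_n,\eta}(\phi_{t_n}).
\]
In the remaining case, $n=m=N$ and $|k|>1/\eta$. Combining Lemma~\ref{lem:pair}(a) and Theorem~\ref{thm:particle} with the exponential decay, we get $|K(x,y)|\leq C(1+|k||x-y|)^{-p}$. Also $|\nabla h|\leq C|k|$. Lemma~\ref{lem:kernel}, with $\ell=\ell'=1/|k|$, gives
\[
\mathsf v_N(t)\leq C|k|^{-d}\,\E Q_{1/|k|}(\phi_{t_N}).
\]

\emph{Early indices.} Here $t-s<2\tau_n$. The quantity $\mathsf v_n(t)$ is the mean of the variance, given $\cH_n$, of $\int gh$, where $h(x):=\E[e_k(X_{s,t}(x))\mid\cG_{n+1}]$. Let $(\zeta_i)$ be a smooth partition of unity at scale $\ell_n$. We claim that
\begin{equation}\label{eq:early}
\Big|\int g\,\zeta_i\,h\Big|\leq C\ell_n^d(1+\ell_n|k|)^{-2p}.
\end{equation}
This is trivial if $\ell_n|k|\leq1$. It follows from Theorem~\ref{thm:particle} if $n<m$ and $n+1$ is late. In all other cases $\cG_{n+1}=\cH_{n+1}$, and we may replace $X$ by $\tilde X$. Outside an event of probability $C(\ell_nk_\nu)^{-2p}$, Lemma~\ref{lem:good} shows that $\nabla\tilde X=\mathrm{Id}+O(\eps)$ in $C^{q-1}$, in the units of generation $n$. Integrating by parts $2p$ times in $x$ proves~\eqref{eq:early}.

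Bound the covariance of two such integrals by the geometric mean of the estimates given by~\eqref{eq:early} and by Lemma~\ref{lem:local}(b). Summing over pairs, we get $\mathsf v_n(t)\leq C\ell_n^d(1+\ell_n|k|)^{-p}$.

\emph{The first term.} The law of $u$ is translation invariant, so $\E e_k(X_{t',t}(x))$ is a multiple of $e_k(x)$. If the index $1$ is early, the first term in~\eqref{eq:martingale} is therefore at most $|\hat g(k)|^2\leq C|k|^{-p}$. If it is late, Theorem~\ref{thm:particle} bounds this term by
\[
C|k|^{-4p}\,\E|\hat\phi_{t_1}(k)|^2\leq C|k|^{-p}\,\E Q_{\ell_1,\eta}(\phi_{t_1}).
\]

\emph{Integration in $t$.} The index $n$ is early on a set of times of measure at most $2\tau_n$. Each point of $\cT_n$ occurs as $t_n$ on a set of measure $\tau_n$. By Propositions~\ref{prop:batchelor} and~\ref{prop:shells},
\[
E_s(k)\leq C|k|^{-p}+C\sum_{n=1}^m\tau_n\ell_n^d(1+\ell_n|k|)^{-p}+C\tau_N|k|^{-d}.
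\]
Since $p>d+1$, the right side is at most $C(|k|^{\alpha-1}+\tau_N)|k|^{-d}\leq C\tau(|k|)|k|^{-d}$.
\end{proof}

\subsection{The lower bound on each mode}\label{ss:lower}

\begin{lemma}\label{lem:flux}
Let $\mu\in C_c^\infty(\R^d)$ be real and even, let $1\leq R\leq k_\nu$, and put $F(t):=\sum_k\mu(k/R)\,\E|\hat\phi_t(k)|^2$. Then $\int_s^\infty|F'|\,\dif t\leq C_\mu$, uniformly for $\mu$ in bounded subsets of $C_c^\infty$. Moreover, there is a constant $\Lambda$ such that, for $C\leq R\leq k_\nu$,
\begin{equation}\label{eq:wide}
\sum_{R/\Lambda\leq|k|\leq\Lambda R}E_s(k)\geq c\,\tau(R).
\end{equation}
If in addition $R\geq1/\eta$, then
\begin{equation}\label{eq:widegrid}
\sum_{R/\Lambda\leq|k|\leq\Lambda R}\ \sum_{t\in\cT_N}\E|\hat\phi_t(k)|^2\geq c .
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the kernel of $\mu(\cdot/R)$. Then $F'(t)=\E K[\phi_t]$, where
\[
K(x,y):=\nabla G(x-y)\cdot(u(t,x)-u(t,y))+2\nu\Delta G(x-y).
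\]
The marginals of $K$ vanish by incompressibility. We have $\nu R^2\leq1/\tau(R)$, and by~\eqref{eq:ubounds},
\[
R\,|u(t,x+r)-u(t,x)|\leq C\tau(R)^{-1}\max\big(R|r|,(R|r|)^\alpha\big).
\]
So Lemma~\ref{lem:kernel} applies to $\tau(R)R^{-d}K$ with $\ell=\ell'=1/R$, and gives $|F'(t)|\leq C_\mu\tau(R)^{-1}\E Q_{1/R}(\phi_t)$. The first claim now follows from Proposition~\ref{prop:shells}.

Choose $\mu\geq0$ equal to $1$ on the unit ball. For $R\geq C$ we have $F(s)\geq1/2$, while $F(t)\to0$ as $t\to\infty$. Hence
\[
\int_s^\infty\E Q_{1/R}(\phi_t)\,\dif t\geq c\,\tau(R).
\]
Apply Proposition~\ref{prop:shells} to each dyadic shell. The frequencies outside $[R/\Lambda,\Lambda R]$ then contribute at most $C\Lambda^{-\sigma}\tau(R)$ to this integral, which proves~\eqref{eq:wide}.

For $R\geq1/\eta$, the same lower bound and~\eqref{eq:mono} give $Q_{1/R}(g)+\sum_{\cT_N}\E Q_{1/R}(\phi_t)\geq c$. The first term is at most $CR^{-2}$. Discarding the distant frequencies by Proposition~\ref{prop:batchelor} proves~\eqref{eq:widegrid}.
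\end{proof}

We now pass from wide shells to single modes, first well beyond the Kolmogorov wavenumber.

\begin{proposition}\label{prop:lowerB}
There is a constant $C_1$ such that $E_s(k)\geq c\tau_N|k|^{-d}$ whenever $C_1/\eta\leq|k|\leq k_\nu/C_1$.
\end{proposition}

\begin{proof}
We write $o(1)$ for quantities that tend to zero uniformly as $\min(\eta|k|,k_\nu/|k|)\to\infty$. For $a\geq0$, let $\mathsf E_a(k):=\sum_{t\in\cT_N}\E|\hat\phi_{t+a\tau_N}(k)|^2$. We first show that, for $1\leq a\leq2$,
\begin{equation}\label{eq:harnack}
|k|^d\,\mathsf E_a(k)\geq c\sum_{|k'-k|\leq c|k|}\mathsf E_0(k')-o(1).
\end{equation}

Fix $t\in\cT_N$, and let $K$ be the covariance kernel of $\E_Be_k(X_{t,t+a\tau_N}(\cdot))$ given $\cH_N$. By~\eqref{eq:duality}, $\E|\hat\phi_{t+a\tau_N}(k)|^2\geq\E K[\phi_t]$. We saw in Section~\ref{ss:upper} that
\[
|K(x,y)|\leq C(1+|k||x-y|)^{-p},\qquad 0\leq K[f]\leq C|k|^{-d}Q_{1/|k|}(f).
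\]

Take a smooth partition $\sum_i\zeta_i^2=1$ at the intermediate scale $(\eta/|k|)^{1/2}$, and points $x_i\in\operatorname{supp}\zeta_i$. Put
\[
A_i:=\nabla\Phi^{N+1}_{t,t+a\tau_N}(x_i),\qquad K_i(r):=\E[e_k(A_ir)\mid\cH_N].
\]
By~\eqref{eq:linear} and~\eqref{eq:onto}, facts (F1) and (F2) apply to $T=A_i^{\mathsf T}k/|k|$. Thus $|K_i(r)|\leq C(1+|k||r|)^{-p}$. Also, the law of $A_i^{\mathsf T}k$ dominates $c|k|^{-d}$ times Lebesgue measure on the ball of radius $c|k|$ about $k$. For this we restrict to the event that the other nearby profiles have norm at most $\eps$, on which we can take $T_0=k/|k|$.

Suppose that $x\in\operatorname{supp}\zeta_i$ and that $|k||x-y|$ is bounded. The difference of the endpoints of the particles from $x$ and $y$ is $A_i(x-y)$, up to an error of mean size $o(1)/|k|$. Here we use that the noise has size $k_\nu^{-1}$. The product of means in $K$ is $o(1)$ by Theorem~\ref{thm:particle}. Hence, when $|k||x-y|$ is bounded,
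\[
K(x,y)=\sum_i\zeta_i(x)\zeta_i(y)K_i(x-y)+o(1).
\]
By the decay of both sides and Schur's test, the associated operators differ by $o(1)|k|^{-d}$ in norm.

View $\zeta_if$ as a function on $\R^d$. Then $K_i[\zeta_if]$ is the mean square of its Fourier transform at $A_i^{\mathsf T}k$. This is at least $c|k|^{-d}G[\zeta_if]$, where $G$ is the convolution kernel of a smooth bump multiplier of width $c|k|$ centered at $k$. By Schur's test again, $\sum_iG[\zeta_if]=G[f]+o(1)\|f\|^2$. We conclude that
\[
|k|^dK[f]\geq c\sum_{|k'-k|\leq c|k|}|\hat f(k')|^2-o(1)\|f\|^2 .
\]
Apply this to the part $f_t$ of $\phi_t$ with frequencies between $|k|/L$ and $L|k|$, and use $K[\phi_t]\geq\frac12K[f_t]-K[\phi_t-f_t]$. After summing over $t$, Proposition~\ref{prop:batchelor} bounds the errors by $o(1)\log L+CL^{-\sigma}$. Letting $L\to\infty$ slowly proves~\eqref{eq:harnack}.

By~\eqref{eq:widegrid} with $R=|k|$, there is a ball in the shell $\{|k|/\Lambda\leq|k'|\leq\Lambda|k|\}$, of radius a small fixed multiple of $|k|$, on which $\mathsf E_0$ has sum at least $c$. Since $\mathsf E_0\geq\mathsf E_1$, inequality~\eqref{eq:harnack} passes this property to each adjacent ball of the same radius, with a smaller constant. A chain of boundedly many such balls in the shell reaches $k$. Choose $C_1$ so large that the errors $o(1)$ are negligible at each step. A last application of~\eqref{eq:harnack} gives $\mathsf E_a(k)\geq c|k|^{-d}$ for $1\leq a\leq2$. The proposition follows from $E_s(k)\geq\tau_N\int_1^2\mathsf E_a(k)\,\dif a$.
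\end{proof}

\begin{proof}[Proof of~\eqref{eq:lower}]
By Proposition~\ref{prop:lowerB}, we may assume that $|k|\leq C_1/\eta$. Then $\ell_m|k|\approx1$. We first find mass at frequencies that are not parallel to $k$. We then show that newborn eddies of generation $m$ scatter this mass into the mode $k$.

\emph{Step 1: mass away from the line $\R k$.} Let $R:=\delta/\ell_m$, where $\delta\leq1/\Lambda$ is a small constant to be chosen. Once $\delta$ is fixed, $R$ is as large as we like, because $|k|\geq C$.

In the shell of~\eqref{eq:wide}, the upper bound gives $E_s(k')\leq C\tau(R)R^{-d}$. The frequencies within distance $cR$ of the line $\R k$ therefore carry at most half of the lower bound in~\eqref{eq:wide}. So there is an even multiplier $\mu$, with $0\leq\mu\leq1$ and supported at distance at least $c$ from this line, whose function $F$ satisfies $\int_s^\infty F\geq c\tau(R)$. It can be chosen from a bounded subset of $C_c^\infty$ that does not depend on $\delta$ or $k$. Lemma~\ref{lem:flux} then gives
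\[
\tau_m\sum_{t\in\cT_m}F(t)\geq\int_s^\infty F-\tau_m\int_s^\infty|F'|\geq(c\delta^{\alpha-1}-C)\tau_m,
\]
with $c$ and $C$ independent of $\delta$. Fix $\delta$ so that $\sum_{t\in\cT_m}F(t)\geq1$.

\emph{Step 2: a short-time expansion.} Fix a point of $\cT_m$ and take it as the origin of time. Use the units of generation $m$, and write $X_a:=X_{0,a}$ and $\Phi_a:=\Phi^m_{0,a}$ for $0<a\leq1$. Let $B_0=0$ and $B^*:=\sup_{r\leq a}|B_r|$. By~\eqref{eq:ubounds}, $|X_r(x)-\Phi_r(x)|\leq C(a+B^*)$ for $r\leq a$. The H\"older bound on $u$ then gives
\[
\Big|X_a(x)-\Phi_a(x)-B_a-\int_0^au_{\geq m}(r,\Phi_r(x))\,\dif r\Big|\leq Ca(a+B^*)^\alpha .
\]
Given $\cH_{m+1}$, the generations after $m$ are centered. Also $|u_m(r,\Phi_r(x))-u_m(0,x)|\leq Ca$, because the centers move with $\Phi$. Hence $h(x):=\E[e_k(X_a(x))\mid\cH_{m+1}]$ satisfies
\[
\big|h(x)-\E[h(x)\mid\cH_m]+2\pi ia\,e_k(\Phi_a(x))\,k\cdot u_m(0,x)\big|\leq Ca^{1+\alpha/2}.
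\]
The covariance of $u_m(0,\cdot)$ is supported in $|x-y|\leq6$, where $|\Phi_a(x)-\Phi_a(y)-(x-y)|\leq Ca$. So the covariance kernel $K$ of $h$, given $\cH_m$, obeys
\[
|K-a^2K_0|\leq Ca^{2+\alpha/2},\qquad K_0(x,y):=4\pi^2e_k(x-y)\,\E\big[(k\cdot u_m(0,x))(k\cdot u_m(0,y))\big].
\]

\emph{Step 3: conclusion.} Return to the original units. The kernel $K_0$ is supported and Lipschitz at scale $\ell_m$, and its marginals vanish because $k\cdot\hat u_m(k)=0$. The kernel $K$ has zero marginals and decays exponentially at scale $\ell_m$.

Moreover, $|h(x)-h(x')|\leq C(|x-x'|/\eta)^{1/2}$. For $a\tau_m\leq\tau_N$ this holds because $|\nabla h|\leq C|k|\leq C/\eta$. Otherwise $m<N$, and it follows by applying Lemma~\ref{lem:pair}(b), with a distant second particle, to the first lifetime of generation $N$. Since $(2+\alpha/2)(1-2\vartheta)\geq2+\alpha/4$, Lemma~\ref{lem:kernel} gives
\[
K[f]\geq a^2K_0[f]-Ca^{2+\alpha/4}\ell_m^dQ_{\ell_m,\eta}(f).
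\]

For $k'$ in the support of $\mu(\cdot/R)$, we have $|k-k'|\approx\ell_m^{-1}$ and $|k\wedge k'|\geq c\ell_m^{-2}$. By~\eqref{eq:uspec},
\[
K_0[f]=4\pi^2\tau_m^2\sum_{k'}\E|k\cdot\hat u_m(k-k')|^2\,|\hat f(k')|^2\geq c\,\ell_m^d\sum_{k'}\mu(k'/R)|\hat f(k')|^2 .
\]
For each $t\in\cT_m$, formula~\eqref{eq:duality} and Jensen's inequality give $\E|\hat\phi_{t+a\tau_m}(k)|^2\geq\E K[\phi_t]$. Summing over $t$, and using Step 1 and Proposition~\ref{prop:shells}, we obtain
\[
\sum_{t\in\cT_m}\E|\hat\phi_{t+a\tau_m}(k)|^2\geq\big(ca^2-Ca^{2+\alpha/4}\big)\ell_m^d .
\]
Integrating over a small fixed interval $0<a<a_0$ yields $E_s(k)\geq c\tau_m\ell_m^d\geq c\tau(|k|)|k|^{-d}$. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

{\small
\begin{thebibliography}{JMDSE26}
\bibitem[ABK26]{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.
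\bibitem[AV25]{AV} S. Armstrong and V. Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11, 2025.
\bibitem[Bat59]{Bat} G. K. Batchelor. Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1. \emph{J. Fluid Mech.} 5:113--133, 1959.
\bibitem[BBPS22]{BBPS} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem[BL87]{BL} V. I. Belinicher and V. S. L'vov. A scale-invariant theory of fully developed hydrodynamic turbulence. \emph{Sov. Phys. JETP} 66, 1987.
\bibitem[BC26]{BC} A. Blumenthal and W. Cooperman. Sparse power spectrum for passive scalars under Pierrehumbert flow. arXiv:2610.31241.
\bibitem[BH24]{BH} A. Blumenthal and M. K. Huynh. Sparsity of Fourier mass of passively advected scalars in the Batchelor regime. arXiv:2410.05473.
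\bibitem[BSW26]{BSW} J. Burczak, L. Sz\'ekelyhidi, Jr. and B. Wu. Scalar anomalous dissipation and optimal regularity via iterated homogenization. arXiv:2604.13912.
\bibitem[CCFS08]{CCFS} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy. Energy conservation and Onsager's conjecture for the Euler equations. \emph{Nonlinearity} 21, 2008.
\bibitem[CCS23]{CCS} M. Colombo, G. Crippa and M. Sorella. Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE} 9, 2023.
\bibitem[CR25]{CR} W. Cooperman and K. Rowan. Fourier mass lower bounds for Batchelor-regime passive scalars. arXiv:2503.05885.
\bibitem[Cor51]{Cor} S. Corrsin. On the spectrum of isotropic temperature fluctuations in an isotropic turbulence. \emph{J. Appl. Phys.} 22, 1951.
\bibitem[DL26]{DL} C. De Lellis. An Obukhov--Corrsin--Yaglom law for a kinematic model of turbulence. arXiv:2611.07076.
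\bibitem[DSY05]{DSY} D. A. Donzis, K. R. Sreenivasan and P. K. Yeung. Scalar dissipation rate and dissipative anomaly in isotropic turbulence. \emph{J. Fluid Mech.} 532, 2005.
\bibitem[FM26]{FM} C. Fefferman and S. Mayboroda. Richardson dispersion, anomalous dissipation, and an Obukhov--Corrsin--Yaglom law for a kinematic model of turbulence. arXiv:2611.07694.
\bibitem[GGM26]{GGM} L. Galeati, F. Grotto and M. Maurelli. Anomalous regularization in Kraichnan's passive scalar model. \emph{Probab. Theory Related Fields} 196:255--291, 2026.
\bibitem[GO11]{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem[HCR25]{HCR} E. Hess-Childs and K. Rowan. Turbulent and intermittent phenomena in a universal total anomalous dissipator. arXiv:2508.00115.
\bibitem[JMDSE26]{JMDSE} R. Jimenez, S. Mayboroda, C. De Lellis, D. N. Spergel and M. Engelstein. Eddies that ride the flow: a model of turbulence with Richardson dispersion and anomalous dissipation. arXiv:2611.07121.
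\bibitem[Kra68]{Kra} R. H. Kraichnan. Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11, 1968.
\bibitem[LM26]{LM} K. L. Liss and J. C. Mattingly. The Batchelor spectrum for a deterministically driven passive scalar. arXiv:2603.08904.
\bibitem[Nas58]{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.
\bibitem[Obu49]{Obu} A. M. Obukhov. Structure of the temperature field in turbulent flow. \emph{Izv. Akad. Nauk SSSR Ser. Geogr. Geofiz.} 13, 1949.
\bibitem[Pen01]{Pen} M. D. Penrose. Random parking, sequential adsorption, and the jamming limit. \emph{Comm. Math. Phys.} 218, 2001.
\bibitem[Row25]{Row} K. Rowan. The Obukhov--Corrsin spectrum of passive scalar turbulence through anomalous regularization. arXiv:2512.02853.
\end{thebibliography}
}

\end{document}
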